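\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}

\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}

\title[Eigenvalue multiplicities on surfaces]{Eigenvalue multiplicities of Schr\"odinger operators on surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the \(k\)-th eigenvalue of a Schr\"odinger operator on a closed surface of Euler characteristic \(\chi<0\) has multiplicity at most \(2k+2-\chi\).
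This halves, for every \(k\), the topological term in Nadirashvili's bound \(2k+1-2\chi\), as S\'evennec did for \(k=2\).
For the Laplacian on an orientable surface of genus \(g\) and gonality \(d\), we also obtain the bound \(2k+g+2d-3\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(S\) be a closed connected surface with a smooth Riemannian metric, let \(V\in C^\infty(S)\) be real valued, and denote by
\[
\lambda_1<\lambda_2\le\lambda_3\le\cdots
\]
the eigenvalues of \(-\Delta+V\).
We are interested in how large the dimension \(m_k\) of the space of solutions of
\begin{equation}
\label{eqEigen}
-\Delta f+Vf=\lambda_k f\quad\text{in \(S\)}
\end{equation}
can be, in terms of \(k\) and of the Euler characteristic \(\chi\) of \(S\).

Cheng~\cite{Cheng} discovered that \(m_k\) has a bound that depends neither on the metric nor on the potential.
His quadratic estimate was made linear by Besson~\cite{Besson} and then refined by Nadirashvili~\cite{Nadirashvili}, who proved that, for \(\chi<0\),
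\begin{equation}
\label{eqNadirashvili}
m_k\le 2k+1-2\chi.
\end{equation}
We refer to \cite{Kokarev} for the history of the subject and for extensions to singular potentials.
These proofs start from an eigenfunction that vanishes to high order at one point, and confront Euler's formula with Courant's nodal domain theorem.
Every additional order of vanishing costs two linear conditions, which explains the factor \(2\) in front of \(\chi\).

For the second eigenvalue, S\'evennec~\cite{Sevennec} removed this factor by showing that, for \(\chi<0\),
\begin{equation}
\label{eqSevennec}
m_2\le 5-\chi.
\end{equation}
He stratifies the unit sphere of the eigenspace according to the topology of the nodal domains and applies a Borsuk--Ulam argument.
His proof uses that there are exactly two nodal domains, and leaves open whether the factor \(2\) can also be removed for the higher eigenvalues.
Much smaller bounds are known under curvature assumptions; see \cite{FortierBourquePetri,LetrouitMachado}.
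For arbitrary metrics and \(k\ge3\), however, we are not aware of any improvement of \eqref{eqNadirashvili}.

We answer this question in the affirmative:

\begin{theorem}
\label{theoremMain}
If \(\chi<0\), then, for every \(k\ge1\),
\begin{equation}
\label{eqMain}
m_k\le 2k+2-\chi.
\end{equation}
If in addition \(k\) is odd, then \(m_k\le 2k+1-\chi\).
\end{theorem}

The surface need not be orientable.
When it is orientable of genus \(g\ge2\), estimate \eqref{eqMain} reads \(m_k\le 2k+2g\), whereas \eqref{eqNadirashvili} reads \(m_k\le 2k+4g-3\).
For \(k=2\), S\'evennec's bound remains smaller than \eqref{eqMain} by one unit.

For the Laplacian one can do better by taking the conformal class into account.
An oriented surface with a metric is a Riemann surface, and its \emph{gonality} is the least degree of a nonconstant meromorphic function on it.
By an independent argument, which involves no nodal set, we establish in Section~\ref{sectionConformal} the following

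\begin{theorem}
\label{theoremConformal}
Assume that \(S\) is orientable, with genus \(g\ge0\) and gonality \(d\).
If \(k\ge2\) and \(V\le\lambda_k\) in \(S\), then
\begin{equation}
\label{eqConformal}
m_k\le 2k+g+2d-3.
\end{equation}
\end{theorem}

The assumption on \(V\) holds for every \(k\) when \(V=0\).
One always has \(d\le\lfloor (g+3)/2\rfloor\), see \cite[Chapter~V]{ACGH}, so the right-hand side of \eqref{eqConformal} never exceeds \(2k+2g\).
For \(g\ge2\) and \(V=0\), Theorem~\ref{theoremConformal} improves \eqref{eqSevennec} in every conformal class whose gonality is not maximal.
For instance, on a hyperelliptic surface the first positive eigenvalue of the Laplacian has multiplicity at most \(g+5\), to be compared with \(2g+3\).

Theorem~\ref{theoremMain} uses very little of equation \eqref{eqEigen}.
By a \emph{nodal domain} of a continuous function \(f\) we mean a connected component of \(\{f\ne0\}\).
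We deduce \eqref{eqMain} in Section~\ref{sectionProofs} from a topological statement:

\begin{theorem}
\label{theoremTopological}
Assume that \(\chi<0\).
Let \(E\) be a finite dimensional space of continuous real functions on \(S\) and let \(X\) be its unit sphere for the uniform norm.
Suppose that there exist \(k\ge1\) and \(\epsilon>0\) such that, for every \(f\in X\),
\begin{enumerate}[\upshape(a)]
\item
\label{itemCourant}
\(f\) has at most \(k\) nodal domains,
\item
\label{itemHeight}
\(\sup_D|f|>2\epsilon\) for every nodal domain \(D\) of \(f\).
\end{enumerate}
Then, \(\dim E\le 2k+2-\chi\).
If \(k\) is odd, then \(\dim E\le 2k+1-\chi\).
\end{theorem}

Following S\'evennec, we cover \(X\) by sets on each of which \(f\) can be told apart from \(-f\) in a locally constant way.
The functions having a nodal domain that carries a noncyclic subgroup of \(\pi_1(S)\) require \(-\chi\) such sets.
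This step is essentially the argument of Otal and Rosas~\cite{OtalRosas} for small eigenvalues of hyperbolic surfaces; see also \cite{BMM}.
In their setting, nodal domains that are disks or annuli do not occur.
Here there can be up to \(k\) of them, and under a perturbation of \(f\) they may merge, enclose one another or wrap around a handle.

Our main task is to handle these domains at a cost that is independent of \(\chi\).
To this end, we replace the outermost disks by at most \(k\) signed points that move continuously with \(f\), and we order these points as in the cell decomposition of configuration spaces of Fox and Neuwirth~\cite{FoxNeuwirth}.
This takes \(2k+1\) sets.
The annuli then require only one more.

We do not determine the largest possible value of \(m_k\).
Colin de Verdi\`ere~\cite{CdV} constructed Schr\"odinger operators with \(m_2=\lfloor(5+\sqrt{49-24\chi})/2\rfloor\).
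In particular, for \(k=2\) and \(\chi=-2\), the right-hand side of \eqref{eqMain} exceeds the optimal value by one.
We do not know whether, for fixed \(k\), a linear growth in \(-\chi\) can actually occur.

\section{Proof of Theorem~\ref{theoremConformal}}
\label{sectionConformal}

In this section, functions are complex valued and \(z=x+iy\) denotes a local holomorphic coordinate.
We write \(\partial h=h_z\dif z\).
For \(h\in W^{1,2}(S)\), the densities \(|h_z|^2\dif x\dif y\) and \(|h_{\bar z}|^2\dif x\dif y\) are globally defined and, by Stokes' theorem, have the same integral.
Hence,
\begin{equation}
\label{eqEnergy}
\int_S|\nabla h|^2=4\int_S|h_z|^2\dif x\dif y.
\end{equation}

We fix a meromorphic function \(\omega\) of degree \(d\).
After composition with a M\"obius transformation, we may assume that it has \(d\) simple poles \(p_1,\dots,p_d\).
The use of such a function to build test functions goes back to Yang and Yau~\cite{YangYau}.
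Here we multiply an eigenfunction by \(\omega\) and by \(\overline\omega\).
We set \(W:=\lambda_k-V\ge0\).

\begin{lemma}
\label{lemmaPair}
Let \(f\in C^\infty(S;\C)\) be a solution of \(-\Delta f=Wf\) such that
\begin{equation}
\label{eqPoles}
f(p_j)=0\quad\text{and}\quad\partial f(p_j)=0\quad\text{for every \(j\in\{1,\dots,d\}\),}
\end{equation}
and
\begin{equation}
\label{eqPeriods}
\int_S\omega\,\partial f\wedge\overline\alpha=0\quad\text{for every holomorphic \(1\)-form \(\alpha\).}
\end{equation}
Then, \(v:=\overline\omega f\) belongs to \(W^{1,2}(S)\) and there exists \(u\in W^{1,2}(S)\), unique up to an additive constant, such that \(\partial u=\omega\,\partial f\).
Moreover, \(-\Delta u=W\omega f\) weakly in \(S\) and
\[
\int_S|\nabla u|^2=\int_S|\nabla v|^2.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemmaPair}]
Near a pole we use the coordinate \(z=1/\omega\).
By \eqref{eqPoles}, we have \(f=b\bar z+r\) with \(b\in\C\), \(r=O(|z|^2)\) and \(\nabla r=O(|z|)\).
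Thus, \(v=b+r/\bar z\) is Lipschitz continuous, and both \(\omega f\) and \(\omega\,\partial f\) are bounded.

By the Hodge decomposition, an \(L^2\) form of type \((1,0)\) which is orthogonal to the holomorphic forms can be written as \(\partial u\) with \(u\in W^{1,2}(S)\).
This gives the existence of \(u\), and its uniqueness up to a constant follows from \eqref{eqEnergy}.
Away from the poles we have \(u_{z\bar z}=\omega f_{z\bar z}\), that is \(-\Delta u=W\omega f\).
Since points have zero capacity, the equation holds weakly in \(S\).
Finally, \(u_z=\omega f_z\) and \(v_z=\overline\omega f_z\) have the same modulus, and we conclude using \eqref{eqEnergy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremConformal}]
Let \(\varphi_1,\dots,\varphi_{k-1}\) be orthonormal eigenfunctions associated with \(\lambda_1,\dots,\lambda_{k-1}\), with \(\varphi_1>0\).
For every \(h\in W^{1,2}(S)\) orthogonal to them, we have
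\begin{equation}
\label{eqRayleigh}
\int_S|\nabla h|^2\ge\int_SW|h|^2,
\end{equation}
and equality implies that \(-\Delta h=Wh\).

The complex solutions of \(-\Delta f=Wf\) form a space of complex dimension \(m_k\).
Conditions \eqref{eqPoles} and \eqref{eqPeriods} amount to \(2d+g\) complex linear equations on this space.
When they hold, we normalize the function \(u\) of Lemma~\ref{lemmaPair} by \(\int_Su\varphi_1=0\), so that \(u\) and \(v\) depend linearly on \(f\).
We further require that \(u\) be orthogonal to \(\varphi_2,\dots,\varphi_{k-1}\) and that \(v\) be orthogonal to \(\varphi_1,\dots,\varphi_{k-1}\).
The total number of equations is
\[
2d+g+(k-2)+(k-1)=2k+g+2d-3,
\]
and it suffices to show that they force \(f=0\).

Let
\[
a:=\int_S|\nabla u|^2=\int_S|\nabla v|^2
\quad\text{and}\quad
b:=\int_SW|\omega f|^2=\int_SW|v|^2.
\]
By \eqref{eqRayleigh} applied to \(v\), we have \(a\ge b\).
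On the other hand, we test the equation satisfied by \(u\) against \(\overline u\).
Since \(W\ge0\), the Cauchy--Schwarz inequality and \eqref{eqRayleigh} applied to \(u\) give
\[
a=\int_SW\omega f\,\overline u
\le b^{1/2}\biggl(\int_SW|u|^2\biggr)^{1/2}
\le b^{1/2}a^{1/2}.
\]
Hence \(a=b\), and \(v\) achieves equality in \eqref{eqRayleigh}.
Therefore,
\[
\Delta(\overline\omega f)=-W\overline\omega f=\overline\omega\,\Delta f,
\]
which means that \(\overline{\omega_z}\,f_z=0\) away from the poles.
As \(\omega\) is not constant, \(\partial f=0\) in \(S\).
Thus \(f\) is constant, and it vanishes by \eqref{eqPoles}.
\end{proof}

\begin{example}
Take \(k=2\) and \(V=0\).
On the sphere, \(g=0\) and \(d=1\), so \eqref{eqConformal} gives Cheng's bound \(m_2\le3\), which is attained by the round metric.
On the torus, \(g=1\) and \(d=2\), and we recover Besson's bound \(m_2\le6\), which is attained by the flat equilateral metric.
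The additive constant in \eqref{eqConformal} thus cannot be lowered.
\end{example}

\section{Fillings and cores}
\label{sectionFillings}

From now on, \(\chi<0\) and functions are real valued.
A \emph{domain} is a nonempty connected open subset of \(S\), and a \emph{curve} is a smooth simple closed curve.
A domain is \emph{inessential} if all its loops are contractible in \(S\), and \emph{essential} otherwise; in the latter case it contains a noncontractible curve.

Every contractible curve in \(S\) bounds a unique closed disk; see \cite{Epstein}.
We say that a set is \emph{enclosed} by an open set \(U\) if it lies in the interior of the disk bounded by some contractible curve in \(U\).
The \emph{filling} \(\widehat D\) of a domain \(D\) is the union of \(D\) and of all the disks bounded by contractible curves in \(D\).
Clearly, \(D\subset D'\) implies \(\widehat D\subset\widehat{D'}\).

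\begin{lemma}
\label{lemmaFilling}
Let \(D\) and \(D'\) be domains.
\begin{enumerate}[\upshape(i)]
\item
\label{itemTransitive}
If a set is enclosed by \(D\) and \(D\) is enclosed by \(D'\), then the set is enclosed by \(D'\).
No domain is enclosed by itself.
\item
\label{itemContractible}
If \(D\) is inessential, then \(\widehat D\) is contractible.
\item
\label{itemDisjoint}
If \(D\) and \(D'\) are disjoint and neither is enclosed by the other, then their fillings are disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Schoenflies theorem, a curve in the interior of a disk bounds a disk in that interior.
This gives the first assertion in \eqref{itemTransitive}, and the second one is immediate.

To prove \eqref{itemContractible}, we exhaust \(D\) by compact connected smooth subsurfaces \(K_j\), each one in the interior of the next.
Every boundary curve of \(K_j\) bounds a disk.
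If none of these disks contained \(K_j\), then \(S\) would be obtained by attaching them to \(K_j\), and \(\pi_1(S)\) would be generated by loops of \(K_j\), which is impossible.
So \(K_j\) is contained in a disk bounded by one of its boundary curves.
It follows that \(\widehat D\) is the union of a sequence of closed disks, each one in the interior of the next, and is therefore contractible.

Under the assumptions of \eqref{itemDisjoint}, let \(B\) and \(B'\) be disks bounded by curves in \(D\) and \(D'\), respectively.
The connected set \(D'\) avoids \(\partial B\) and does not lie in \(B\), whence \(D'\cap B=\emptyset\).
Likewise, \(D\cap B'=\emptyset\).
If \(B\) met \(B'\), then, as it avoids \(\partial B'\), it would be contained in \(B'\).
This is excluded since \(\partial B\subset D\).
\end{proof}

We fix an auxiliary hyperbolic metric on \(S\) and denote by \(|A|\) the hyperbolic area of a set \(A\), so that \(|S|=-2\pi\chi\).
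Geodesics are understood with respect to this metric.
For a domain \(D\), let \(G_D\) be the image of \(\pi_1(D)\) in \(\pi_1(S)\), which is defined up to conjugacy.
We use the following standard construction; see \cite[Chapter~1]{Buser} for the straightening of curves.

\begin{lemma}
\label{lemmaCore}
To every domain \(D\) one can associate a closed set \(D^*\subset S\) with the following properties:
\begin{enumerate}[\upshape(i)]
\item
\(D^*\) is the closure of its interior, \(|D^*|\) is an integer multiple of \(2\pi\), and \(D^*=\emptyset\) if and only if \(G_D\) is trivial or cyclic.
\item
If \(D\cap D'=\emptyset\), then \(|D^*\cap D'^*|=0\).
\item
\label{itemCoreStable}
There exists a compact connected set \(K\subset D\) such that \(D^*\subset D'^*\) for every domain \(D'\supset K\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(K\) be a compact connected smooth subsurface, and let \(\widehat K\) be its union with the disks bounded by its contractible boundary curves.
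If \(\widehat K\) is a disk, an annulus or a M\"obius band, we set \(K^*:=\emptyset\).
Otherwise, \(\chi(\widehat K)<0\), and the boundary curves of \(\widehat K\) are noncontractible.
They straighten to simple closed geodesics that are pairwise disjoint or equal, and the interior of \(\widehat K\) is isotopic to a component of the complement of these geodesics.
We denote by \(K^*\) the closure of this component.
By the Gauss--Bonnet formula, \(|K^*|=-2\pi\chi(\widehat K)\).

In the latter case, the subgroup of \(\pi_1(S)\) carried by \(K\) is not cyclic, and \(K^*\) is the projection to \(S\) of the convex hull of its limit set.
Hence \(K^*\) is nondecreasing in \(K\).
If two such subsurfaces \(K\) and \(L\) are disjoint, then so are \(\widehat K\) and \(\widehat L\), as in Lemma~\ref{lemmaFilling}.
Straightening all their boundary curves at once, we get \(|K^*\cap L^*|=0\).

Two nested sets with the same area coincide whenever each is the closure of its interior.
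Thus, along an exhaustion of \(D\) by compact connected subsurfaces \(K_j\), the sets \(K_j^*\) are eventually equal, and we define \(D^*\) as their final value.
The three properties follow, since an increasing union of cyclic subgroups of \(\pi_1(S)\) is cyclic.
\end{proof}

\section{Essential nodal domains}
\label{sectionEssential}

In this section and the next one, \(X\), \(k\) and \(\epsilon\) are as in Theorem~\ref{theoremTopological}.

\begin{definition}
A set \(A\subset X\) \emph{admits a sign} if \(A=-A\) and there exists a locally constant function \(\sigma:A\to\{-1,1\}\) such that \(\sigma(-f)=-\sigma(f)\) for every \(f\in A\).
\end{definition}

Here \(A\) carries the relative topology, and need be neither open nor closed.

Given \(f\in X\), we denote by \(P(f)\) the union of the sets \(D^*\) over the positive nodal domains \(D\) of \(f\).
By Lemma~\ref{lemmaCore}, we have \(|P(f)\cap P(-f)|=0\) and
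\[
e(f):=\frac{|P(f)|+|P(-f)|}{2\pi}\in\{0,1,\dots,-\chi\}.
\]

\begin{proposition}
\label{propositionLarge}
For every \(j\in\{1,\dots,-\chi\}\), the set \(A_j:=\{f\in X:e(f)=j\}\) admits a sign.
\end{proposition}

\begin{proof}
Let \(f\in A_j\).
A compact connected subset of a nodal domain of \(f\) lies in a nodal domain of \(h\) with the same sign, provided that \(h\) is close enough to \(f\).
By Lemma~\ref{lemmaCore}\,\eqref{itemCoreStable}, we then have
\[
P(f)\subset P(h)\quad\text{and}\quad P(-f)\subset P(-h).
\]
If also \(h\in A_j\), then in each inclusion both sets have the same area.
As they are the closures of their interiors, they are equal.
Hence, the pair \((P(f),P(-f))\) is locally constant on \(A_j\).
Its two entries are distinct because \(j\ge1\).
We fix a total order on the family of sets that occur, and put \(\sigma(f)=1\) if \(P(f)\) precedes \(P(-f)\), and \(\sigma(f)=-1\) otherwise.
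\end{proof}

Let \(Y\) be the set of \(f\in X\) such that every inessential nodal domain of \(f\) is enclosed by an essential nodal domain of \(f\).
In particular, each \(f\in Y\) has at least one essential nodal domain.

\begin{proposition}
\label{propositionAnnuli}
The set \(A_0:=\{f\in Y:e(f)=0\}\) admits a sign.
\end{proposition}

By a \emph{marking} of \(f\) we mean a finite family of pairwise disjoint noncontractible curves in \(\{f\ne0\}\), with at least one curve in each essential nodal domain.
The proposition rests on the fact that no new essential domain appears near an element of \(Y\):

\begin{lemma}
\label{lemmaMarking}
Every marking of \(f\in Y\) is a marking of all \(h\in X\) sufficiently close to \(f\).
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemmaMarking}]
For each inessential nodal domain of \(f\), we select a curve that encloses it and lies in an essential nodal domain.
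For each essential nodal domain \(D\) of \(f\), we then take a compact connected set \(K_D\subset D\) that contains \(D\cap\{|f|\ge\epsilon\}\), together with the selected curves and the curves of the marking that lie in \(D\).
Let \(h\in X\) be so close to \(f\) that \(\|h-f\|_\infty<\epsilon\) and \(h\) does not vanish on any \(K_D\).

It suffices to show that each essential nodal domain \(D'\) of \(h\) meets, and thus contains, some \(K_D\).
By assumption \eqref{itemHeight}, there exists \(p\in D'\) with \(|h(p)|>2\epsilon\), whence \(|f(p)|>\epsilon\).
If the nodal domain of \(f\) containing \(p\) is essential, we are done.
Otherwise, \(p\) lies in a disk whose boundary is contained in some \(K_D\).
Being essential, \(D'\) is not contained in this disk, so it meets the boundary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionAnnuli}]
We enumerate the unoriented primitive closed geodesics of \(S\).
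For each of them, \(\gamma\), let \(S_\gamma\) be the covering of \(S\) associated with the maximal cyclic subgroup \(\langle\gamma\rangle\).
It is an open cylinder or an open M\"obius band, and we choose one of its ends once and for all.
Given two disjoint noncontractible curves in \(S_\gamma\), exactly one of them separates the other from this end, and we say that it \emph{comes first}.
This is a total order on every finite family of disjoint noncontractible curves.

Let \(f\in A_0\) and let \(D\) be an essential nodal domain of \(f\).
Since \(D^*=\emptyset\), the group \(G_D\) is conjugate to a subgroup of \(\langle\gamma_D\rangle\) for a unique primitive closed geodesic \(\gamma_D\).
This geodesic is determined by any noncontractible curve in \(D\).
Let \(\gamma\) be the first of the geodesics \(\gamma_D\) in our enumeration.

We recall that a conjugate \(\tau\langle\gamma\rangle\tau^{-1}\) meets \(\langle\gamma\rangle\) nontrivially only if \(\tau\in\langle\gamma\rangle\).
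Therefore, if \(\gamma_D=\gamma\), exactly one component \(\widetilde D\) of the preimage of \(D\) in \(S_\gamma\) contains noncontractible loops.
For the same reason, every noncontractible curve in \(D\) has exactly one closed lift, which is a noncontractible curve in \(\widetilde D\).

We take a marking of \(f\) and lift those of its curves that lie in domains with \(\gamma_D=\gamma\).
Let \(c\) be the curve whose lift comes first, and define \(\sigma(f)\) as the sign of \(f\) on \(c\).

This value does not depend on the marking.
Indeed, let \(c'\) be obtained from a second marking, and suppose that \(c\) and \(c'\) lie in distinct nodal domains \(D\) and \(D'\).
The first marking has a curve in \(D'\), whose lift is separated from the chosen end by the lift of \(c\).
By connectedness, the same holds for all of \(\widetilde{D'}\), and in particular for the lift of \(c'\).
Exchanging the two markings, we find that each of the lifts of \(c\) and \(c'\) comes before the other, which is absurd.

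Thus \(\sigma\) is well defined, and it is clearly odd.
The curve \(c\) is determined by the marking alone.
By Lemma~\ref{lemmaMarking}, we may use the same marking for all elements of \(A_0\) near \(f\), so \(\sigma\) is locally constant.
\end{proof}

\section{Signed configurations}
\label{sectionConfigurations}

We now turn to the functions outside \(Y\).

\begin{proposition}
\label{propositionDisks}
The set \(X\setminus Y\) can be covered by \(2k+1\) subsets of \(X\) that admit a sign.
If \(k\) is odd, then \(2k\) subsets suffice.
\end{proposition}

We first reduce the sets under consideration to a finite list.
Given a covering of \(S\) by open disks \(B_1,\dots,B_M\), we write, for \(f\in X\) and \(s>0\),
\[
\mu_i(f):=\inf_{B_i}|f|
\quad\text{and}\quad
U_s(f):=\bigcup_{\mu_i(f)\ge s}B_i.
\]
Each \(\mu_i\) is even and \(1\)-Lipschitz on \(X\), and \(f\) has a constant sign on each component of \(U_s(f)\).

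\begin{lemma}
\label{lemmaCovering}
There exist \(0<\delta<\epsilon\) and a covering of \(S\) by open disks \(B_1,\dots,B_M\) such that, for every \(f\in X\),
\begin{enumerate}[\upshape(i)]
\item
\label{itemSeed}
each nodal domain of \(f\) contains a disk \(B_i\) with \(\mu_i(f)>\epsilon\),
\item
\label{itemFew}
the disks \(B_i\) with \(\mu_i(f)>\epsilon\) lie in at most \(k\) components of \(U_\delta(f)\).
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lemmaCovering}]
Let \(f\in X\).
By assumption \eqref{itemCourant}, the compact set \(\{|f|\ge\epsilon/2\}\) is contained in a union of at most \(k\) compact connected subsets of \(\{f\ne0\}\).
For \(h\) in a neighborhood of \(f\), this union contains \(\{|h|\ge\epsilon\}\), and \(|h|\) is bounded from below on it by a fixed positive number.
By compactness of \(X\), there thus exists \(0<\delta<\epsilon\) such that, for every \(f\in X\), the set \(\{|f|\ge\epsilon\}\) meets at most \(k\) components of \(\{|f|>2\delta\}\).

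Since \(X\) is equicontinuous, we can choose the disks so that every \(f\in X\) has oscillation less than \(\delta\) on each of them.
Then, \eqref{itemSeed} follows from assumption \eqref{itemHeight}, and \eqref{itemFew} from the inclusion \(\{|f|>2\delta\}\subset U_\delta(f)\).
\end{proof}

A \emph{signed configuration} is a finite subset of \(S\) each of whose points carries one sign, \(+\) or \(-\).

\begin{lemma}
\label{lemmaConfiguration}
There exist a symmetric set \(O\) with \(X\setminus Y\subset O\subset X\) and, for every \(f\in O\), a signed configuration \(Z(f)\) such that
\begin{enumerate}[\upshape(i)]
\item
\label{itemCardinal}
\(1\le\#Z(f)\le k\),
\item
\label{itemOdd}
\(Z(-f)\) is obtained from \(Z(f)\) by reversing all signs,
\item
\label{itemContinuation}
for every \(p\in Z(f)\), there exists a continuous map \(h\mapsto p(h)\), defined on a neighborhood of \(f\) in \(O\), such that \(p(f)=p\) and \(p(h)\) is a point of \(Z(h)\) with the same sign as \(p\).
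\end{enumerate}
\end{lemma}

We call \(p(h)\) a \emph{continuation} of \(p\).
Note that \(Z(h)\) may have further points, anywhere in \(S\).

\begin{proof}[Proof of Lemma~\ref{lemmaConfiguration}]
We use the covering given by Lemma~\ref{lemmaCovering}.
When \(\mu_i(f)>\epsilon\) and \(0<s\le\delta\), we denote by \(D_i(f,s)\) the component of \(U_s(f)\) that contains \(B_i\).
It is nonincreasing in \(s\).
We say that the index \(i\) is \emph{exposed} for \(f\) if
\begin{itemize}
\item \(\mu_i(f)>\epsilon\),
\item \(D_i(f,\delta/2)\) is inessential,
\item \(B_i\) is not enclosed by the part of \(U_{\delta/2}(f)\) where \(f\) has the sign opposite to its sign on \(B_i\).
\end{itemize}
Let \(O_i\) be the set of \(f\in X\) for which \(i\) is exposed, and let \(O:=\bigcup_iO_i\).
Each \(O_i\) is symmetric.
It is also open: for \(h\) close to \(f\), we have \(U_{\delta/2}(h)\subset U_{\delta/2}(f)\), and \(h\) has the same sign as \(f\) on the latter set.

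Let us show that \(X\setminus O\subset Y\).
Take \(f\notin O\) and an inessential nodal domain \(D\) of \(f\).
By Lemma~\ref{lemmaCovering}\,\eqref{itemSeed}, it contains a disk \(B_i\) with \(\mu_i(f)>\epsilon\), and \(D_i(f,\delta/2)\subset D\) is inessential.
As \(i\) is not exposed, \(B_i\) lies inside a curve on which \(f\) has the opposite sign.
This curve avoids \(D\), so \(D\) is enclosed by another nodal domain.
If the latter is inessential, we repeat the argument.
By Lemma~\ref{lemmaFilling}\,\eqref{itemTransitive}, the nodal domains obtained in this way are distinct and all of them enclose \(D\).
The process must therefore stop at an essential one, whence \(f\in Y\).

We next construct the points.
Let \(\mathcal D\) be the finite family of inessential domains that are unions of disks of the covering.
Let \(\Sigma\) be the simplicial complex whose vertices are the elements of \(\mathcal D\) and whose simplices are the chains for inclusion.
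There exists a continuous map
\[
\Phi:\Sigma\to S
\]
that sends each simplex into the filling of its largest vertex.
Indeed, we argue by induction on the dimension.
Once \(\Phi\) is defined on the boundary of a simplex with largest vertex \(D\), it maps this boundary into \(\widehat D\) by monotonicity of fillings.
Since \(\widehat D\) is contractible, \(\Phi\) extends to the simplex with values in \(\widehat D\).

For \(f\in O_i\), the domains \(D_i(f,s)\) with \(\delta/2\le s\le\delta\) form a chain in \(\mathcal D\).
Let \(b_i(f)\) be the point of \(\Sigma\) whose barycentric coordinate at the vertex \(D\) is
\[
\frac2\delta\int_{\delta/2}^{\delta}\mathbf 1_{\{D_i(f,s)=D\}}\dif s.
\]
If \(f,h\in O_i\), then \(U_s(f)=U_s(h)\) unless \(s\) is within distance \(\|f-h\|_\infty\) of one of the numbers \(\mu_1(f),\dots,\mu_M(f)\).
Hence \(b_i\) is continuous, and
\[
a_i:=\Phi\circ b_i:O_i\to S
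\]
is continuous and even.
By construction, \(a_i(f)\) belongs to the filling of \(D_i(f,\delta/2)\).

We define \(Z(f)\) as the set of points \(a_i(f)\) with \(i\) exposed for \(f\), and we give to \(a_i(f)\) the sign of \(f\) on \(B_i\).
No point receives both signs.
In fact, if \(i\) and \(j\) are exposed and \(f\) has opposite signs on \(B_i\) and \(B_j\), then \(D_i(f,\delta/2)\) and \(D_j(f,\delta/2)\) are disjoint and neither is enclosed by the other.
By Lemma~\ref{lemmaFilling}\,\eqref{itemDisjoint}, we get \(a_i(f)\ne a_j(f)\).

For a given \(f\), the point \(a_i(f)\) depends on \(i\) only through the component \(D_i(f,\delta)\).
Property \eqref{itemCardinal} thus follows from Lemma~\ref{lemmaCovering}\,\eqref{itemFew}.
Properties \eqref{itemOdd} and \eqref{itemContinuation} hold because each \(a_i\) is even and continuous on the open set \(O_i\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionDisks}]
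We represent \(S\) as a regular polygon whose sides are identified in pairs and whose vertices are all identified to one point \(o\).
Thus \(S\) is the disjoint union of \(\{o\}\), of finitely many open edges and of an open cell \(C\).
We number and orient the edges.
We place the polygon in the plane with one vertex at the top and one at the bottom.
For a point of \(C\), let \(y\) be its height and let \(x\in(0,1)\) be its relative position in the horizontal chord through it.
Then, \((x,y)\) are continuous coordinates on \(C\), and
\begin{equation}
\label{eqEdge}
\min\{x,1-x\}\to0\quad\text{as a point of \(C\) tends to a point of an open edge.}
\end{equation}
We order \(S\setminus\{o\}\) by listing first the points of the edges, according to the numbering and the orientations, and then the points of \(C\), lexicographically in \((x,y)\).

With \(O\) and \(Z\) as in Lemma~\ref{lemmaConfiguration}, we define for \(f\in O\)
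\[
\kappa(f):=\#\bigl(Z(f)\setminus\{o\}\bigr)+\#\,x\bigl(Z(f)\cap C\bigr)\in\{0,1,\dots,2k\}.
\]
The second term is the number of distinct values taken by \(x\) on \(Z(f)\cap C\).
We claim that each of the \(2k+1\) level sets of the even function \(\kappa\) admits a sign.

If \(\kappa(f)=0\), then \(Z(f)=\{o\}\) and we let \(\sigma(f)\) be the sign of this point.
By Lemma~\ref{lemmaConfiguration}, \(\sigma\) is odd and locally constant on \(\{\kappa=0\}\).

If \(\kappa(f)\ge1\), we let \(\sigma(f)\) be the sign of the first point of \(Z(f)\setminus\{o\}\), which is again odd in \(f\).
We choose a continuation of each point of this set.
For \(h\) close to \(f\), the continuations are distinct and differ from \(o\), those of the points of \(C\) stay in \(C\), and distinct values of \(x\) remain distinct.
They therefore already contribute at least \(\kappa(f)\) to \(\kappa(h)\).
If \(\kappa(h)=\kappa(f)\), we deduce that
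\begin{itemize}
\item every point of \(Z(h)\setminus\{o\}\) is one of the continuations,
\item two points of \(C\) with the same value of \(x\) have continuations with the same value of \(x\),
\item a point of an edge has its continuation on that edge, since otherwise, by \eqref{eqEdge}, a new value of \(x\) would appear near \(0\) or \(1\).
\end{itemize}
Hence, the continuations give a bijection from \(Z(f)\setminus\{o\}\) onto \(Z(h)\setminus\{o\}\) that preserves the order and the signs.
Thus \(\sigma(h)=\sigma(f)\), and the claim follows.

Assume now that \(k\) is odd.
On the set \(\{f\in O:\#Z(f)=k\}\), the continuations exhaust the configuration, so the sign carried by the majority of the points is locally constant and odd.
On the rest of \(O\) we have \(\kappa\le2k-2\).
In this case, we therefore need only \(1+(2k-1)\) sets.
\end{proof}

\section{Proofs of Theorems~\ref{theoremMain} and~\ref{theoremTopological}}
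\label{sectionProofs}

\begin{proof}[Proof of Theorem~\ref{theoremTopological}]
The set \(Y\) is covered by \(A_0,A_1,\dots,A_{-\chi}\).
By Propositions~\ref{propositionLarge}, \ref{propositionAnnuli} and~\ref{propositionDisks}, the sphere \(X\) is thus covered by nonempty sets \(X_1,\dots,X_n\) that admit a sign, where
\[
n\le(1-\chi)+(2k+1),
\]
and one set can be spared when \(k\) is odd.
Denoting by \(X_j^+\) and \(X_j^-\) the subsets of \(X_j\) where the sign is \(1\) and \(-1\), we define
\[
F_j(f):=\dist(f,X_j^-)-\dist(f,X_j^+).
\]
The function \(F_j\) is continuous and odd on \(X\).
It does not vanish on \(X_j\), because the sign is locally constant there.
Hence, \((F_1,\dots,F_n)\) is a continuous odd map from \(X\) to \(\R^n\setminus\{0\}\).
By the Borsuk--Ulam theorem, \(\dim E\le n\).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremMain}]
We apply Theorem~\ref{theoremTopological} to the space \(E\) of real solutions of \eqref{eqEigen}.
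We use two classical facts, for which we refer to \cite{Cheng}: a nonzero element of \(E\) has at most \(k\) nodal domains, and its zero set is a finite union of arcs, hence has measure zero.
The first one is assumption \eqref{itemCourant}, and it remains to check \eqref{itemHeight}.
Integrals and areas now refer to the original metric.

Let \(D\) be a nodal domain of \(f\in X\), and let \(f_D\) be equal to \(f\) in \(D\) and to \(0\) elsewhere.
Then \(f_D\in W^{1,2}(S)\) and, testing \eqref{eqEigen} against it, we get
\[
\int_S|\nabla f_D|^2=\int_S(\lambda_k-V)f_D^2.
\]
By the Sobolev and H\"older inequalities,
\[
\|f_D\|_{L^4}^2
\le C_1\|f_D\|_{W^{1,2}}^2
\le C_2\|f_D\|_{L^2}^2
\le C_2\operatorname{area}(D)^{1/2}\|f_D\|_{L^4}^2,
\]
with constants independent of \(f\) and \(D\).
Thus, \(\operatorname{area}(D)\ge C_2^{-2}\).

For each \(f\in X\), the area of \(\{|f|\le t\}\) tends to zero with \(t\).
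Moreover, \(\{|h|\le t/2\}\subset\{|f|\le t\}\) whenever \(\|h-f\|_\infty\le t/2\).
By compactness of \(X\), there exists \(\epsilon>0\) such that
\[
\operatorname{area}\bigl(\{|f|\le2\epsilon\}\bigr)<C_2^{-2}\quad\text{for every \(f\in X\).}
\]
No nodal domain can then be contained in \(\{|f|\le2\epsilon\}\), which gives \eqref{itemHeight}.
\end{proof}

\end{document}
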